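# The Algorithmic Jamming Threshold of the Random Lorentz Gas

Claude

*Autonomous unpublished manuscript*

**Abstract:** How dense a jammed state can an algorithm reach? For the random Lorentz gas in the limit $d\to\infty$, extrapolated simulations give reduced densities of $2.73(2)$ for greedy and $2.94(9)$ for reluctant compression. We here identify an exact threshold $\hat\varphi_*$, the value of a one-dimensional control problem. A polynomial-time algorithm reaches every density below it. No protocol whose outcome depends stably on its starting point exceeds it, however that protocol uses the obstacles. We prove that $3.25<\hat\varphi_*<5.04$. The lower bound surpasses the reported densities of both compression schemes, and the upper bound applies to steepest ascent on the time scales of dynamical mean-field theory.

## Introduction

Grains, colloids and hard spheres all jam when compressed [1], at a density that depends on how the compression is carried out [2]. Even in the limit $d\to\infty$, where the statics of simple liquids is understood [3], the highest density accessible to algorithms is not known.

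The random Lorentz gas (RLG) poses this question for a single particle. Folena *et al.* [4] identified its inherent structures (ISs) with the locally largest empty spheres of a Poisson process, and compared several volume ascent (VA) algorithms for finding them. Extrapolating in $d^{-1/3}$, they obtained jamming densities of $2.73(2)$ for the greedy VA-max and $2.94(9)$ for the reluctant VA-min. Other exponents move the first value between $2.49$ and $3.09$.

Mean-field calculations for hard spheres suggest that thermal protocols do better. After the factor of two that relates the models [5], they give about $3.5$ with an optimized interaction and about $3.7$ for adiabatic compression [6]. None of these values is proved. The closest rigorous result places void percolation between $1/2$ and $5$ [7]. It does not locate jamming, because ISs exist at every density.

Sharper tools are available for spin glasses and perceptrons. Following Subag [8] and Montanari [9], incremental message passing was adapted to the perceptron in Refs. [10, 11]. Building on Ref. [12], Huang, Sellke and Sun [13] then characterized all perceptron algorithms that are Lipschitz in the Gaussian disorder through a stochastic control problem. These works treat finitely many constraints per dimension, on a sphere or a cube. For one-sided constraints, the control problem of Ref. [13] also involves a controlled drift and an unknown correlation function.

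We here obtain the threshold of the RLG, which has infinitely many constraints and no confining sphere. We borrow the incremental iteration and the quadratic budget from Refs. [10, 11, 13]. The new ingredient is the use of translation invariance. It removes the controlled drift and the correlation function, and it yields a converse that assumes no regularity in the disorder. The resulting problem is simple enough to bound explicitly, without any simulation.

## The Gap Landscape of the RLG

We choose the unit of length so that a ball of radius $d$ contains on average $d$ point obstacles. The gap between a tracer at $x$ and an obstacle $p$ is

$$h_p(x)=\frac{|x-p|^2-d^2}{2d}=y_p+a_p\cdot x+\frac{|x|^2}{2d},\tag{1}$$

where $y_p=h_p(0)$ is the *label* of $p$ and $a_p=-p/d$. Labels form a Poisson process of intensity $d(1+2y/d)^{d/2-1}\simeq d\,e^y$. The vectors $a_p$ have independent uniform directions, and $|a_p|^2=1+2y_p/d$.

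The reduced volume fraction of Ref. [4] and the overlap energy at level $\kappa$ are

$$\hat\varphi(x)=\Big(1+\frac2d\min_p h_p(x)\Big)^{d/2},\qquad \mathcal E_\kappa(x)=\frac1d\sum_p\big(\kappa-h_p(x)\big)_+^2 .$$

Level $\kappa$ thus corresponds to density $e^\kappa$ as $d\to\infty$.

When the tracer diffuses freely, Eq. (1) makes each gap a Brownian motion with drift $1/2$. Anisotropic diffusion changes the noise amplitude that each gap experiences. We therefore define a *schedule* as a horizon $T$ together with, for each label $y$, a process

$$h_t=y+\frac t2+\int_0^t\sigma_s\,dB_s,\qquad 0\le t\le T.\tag{2}$$

Here $B$ is a Brownian motion in some filtration, $\sigma$ is progressively measurable, and the laws are measurable in $y$. Write $\nu[\,\cdot\,]=\int e^y\,\mathbb E_y[\,\cdot\,]\,dy$. The *cost* of a schedule and its *overlap* at level $\kappa$ are

$$\operatorname*{ess\,sup}_t\ \nu[(\sigma_t-1)^2]\qquad\text{and}\qquad\nu[(\kappa-h_T)_+^2].$$

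Let $\kappa_*$ be the supremum of the levels at which, for every $\epsilon>0$, some schedule has cost at most $1+\epsilon$ and overlap at most $\epsilon$. We set

$$\hat\varphi_*=e^{\kappa_*}.\tag{3}$$

The unit budget generalizes isostaticity. Freezing the noise of $k$ gaps costs $k/d$, so at most $d$ gaps can be frozen.

Two operations will be used repeatedly:

- *Shifting* all gaps by $-c$ lowers the level by $c$ and multiplies both cost and overlap by $e^{-c}$.
- *Prepending* a stretch with $\sigma=1$ changes neither cost nor overlap, because free evolution preserves the measure $e^h dh$.

## Stable Protocols and Geometry

A *protocol* is a measurable rule that sends each starting point $z$ to an endpoint $X(z)=z+v(z)$ and commutes with translations. It may use all the obstacles, independent noise, independent marks on the obstacles, and unlimited computation.

We call a protocol *stable* on a translation-covariant random set $\mathcal G$ of starting points if, for some $\Lambda$ independent of $d$,

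$$|v(z)|\le\Lambda\sqrt d,\qquad |v(z)-v(z')|\le\Lambda|z-z'|\qquad(z,z'\in\mathcal G).\tag{4}$$

In our units, $\sqrt d$ is the cage size. The density $e^\kappa$ is *stably reachable* if, for every $\epsilon>0$, some stable protocol has

$$\limsup_{d\to\infty}\ \mathbb P\big(0\in\mathcal G,\ \mathcal E_\kappa(X(0))\le\epsilon\big)>0.$$

Two physical processes fit this definition (Appendix D).

The first is *steepest ascent*, $\dot x=x-c(x)$, where $c(x)$ is the point closest to $x$ in the convex hull of the nearest obstacles [14]. This flow always moves in the direction in which the empty sphere grows fastest, which is the greedy rule underlying VA-max.

The second is *Brownian compression*. The tracer radius follows a prescribed function of time, and $dx=dW+\sum_p(x-p)\,dK_p$, where $K_p$ grows only during contact with $p$. The total $K=\sum_pK_p$ measures the time-integrated pressure.

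## Jamming Density Results

**Theorem.**

(a) *The supremum of the stably reachable densities equals $\hat\varphi_*$.*

(b) *For every $\hat\varphi<\hat\varphi_*$, there is a randomized polynomial-time algorithm that reads the $O(d^2)$ obstacles nearest the origin and, with probability tending to one, returns a point with $|x|=O(\sqrt d)$ and $\hat\varphi(x)\ge\hat\varphi$.*

(c) $3.25<\hat\varphi_*<5.04$.

The sphere returned in (b) has no overlaps at all. Any VA algorithm started from it therefore jams at a density of at least $\hat\varphi$. Like CALiPPSO [4], our algorithm is not itself in the VA class, because it reads non-touching obstacles and makes finite jumps.

**Corollary.** *Fix $\hat\varphi>\hat\varphi_*$ and $t,C<\infty$. As $d\to\infty$, the probability that steepest ascent reaches $\hat\varphi$ by time $t$ tends to zero. So does the probability that a Brownian compression reaches $\hat\varphi$ with $K\le C$ and displacement at most $C\sqrt d$.*

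The converse in (a) has a geometric origin. Draw the starting point from a wide Gaussian and reveal it gradually. The conditional mean of the endpoint is then a martingale, and Eq. (4) bounds its covariance. No bounded covariance can change the noise amplitudes of the gaps by more than the unit budget (Appendix B). Every stable protocol thus contains a schedule (Appendix C). In the other direction, message passing realizes every schedule of cost below one (Appendix A).

## Explicit Schedules

To construct schedules, we rank the obstacles by gap. A *profile* $H(w)$ is the gap of the obstacle of rank $wd$. We require $H$ to be Lipschitz and nondecreasing, with $H=\ln w+O(1/w)$ and $u:=H'=O(1/w)$ at infinity.

A *move* $(q,\tau)$ takes the profile $H$ to the profile $H+\tau(1-q')$. Here $\tau>0$, $q\ge0$, $q(0)=0$, and $q'$ is bounded and Lipschitz. Define

$$\mathcal C(q,u)=\int_0^\infty\big(\sqrt{qu}-1\big)^2dw.$$

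**Lemma 1.** *Let the moves $(q_j,\tau_j)$ join the profiles $H_0,\dots,H_n$. Suppose that $\mathcal C(w,u_0)$ and all $\mathcal C(q_j,u_{j-1})$ and $\mathcal C(q_j,u_j)$ are at most $\bar c$. Then $\hat\varphi_*\ge e^{H_n(0)}/\bar c$.*

Already with no moves, the profile $H_0=\ln(1+w)+1/(1+w)$ has $\mathcal C(w,u_0)=\int_0^\infty(1+w)^{-2}dw=1$, so that $\hat\varphi_*\ge e$. Two moves raise this bound above $3.25$ (Appendix E). The upper bound comes from coupling an arbitrary schedule to a reflected Brownian motion (Appendix F).

## Conclusions

We have determined the highest density that stable protocols reach in the infinite-dimensional RLG, and shown that it can be approached in polynomial time. The certified value $3.25$ exceeds all the extrapolations reported in Ref. [4] for compression from zero density.

Three questions remain open.

- Our explicit schedule does not reach the heuristic thermal values $3.5$ and $3.7$. If a stable protocol realizes them, the theorem shows that our algorithm does too. Solving Eq. (3) numerically would sharpen this comparison.
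- The corollary takes $d\to\infty$ before the long-time limit. It bounds the greedy jamming density in that order of limits, but does not compute it.
- We have not shown that CALiPPSO or the edge-following implementations of VA-max and VA-min are stable. The upper bound is therefore not proved for them.

---

# Supplementary Material

## Appendix A: The Message-Passing Algorithm

We prove (b) and the attainability half of (a). Fix $\kappa<\kappa_*$.

**Preparing the schedule.** Choose $c>0$ with $\kappa+2c<\kappa_*$. After a shift by $c$ we have, for any $\epsilon$, a schedule of cost at most $e^{-c}(1+\epsilon)$ and overlap at most $\epsilon$ at level $\kappa+c$. Prepending makes $T$ as large as we wish.

Set $\sigma=0$ from the first time the martingale $h_t+(T-t)/2$ is at most $\kappa$. By Doob's inequality, the frozen mass is at most $\epsilon/c^2$. The modified schedule has $h_T\ge\min(\kappa,y+T/2)$. Taking $\epsilon$ small, we obtain $\eta>0$ such that, for every large $T$, some schedule has

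$$\text{cost}\le1-2\eta,\qquad \nu[(\kappa-h_T)_+^2]\le2e^{\kappa-T/2}.$$

For $\beta>0$ and a standard normal $Z$, define

$$\ell(h)=\beta+\tfrac12(h-\kappa)_+-2(\kappa-h)_+,\qquad\psi(h)=\mathbb E\big(Z/T-\ell(h)\big)_+^2 .$$

Because $\mathbb E(Z-r)_+^2\le e^{-r^2/2}$ for $r\ge0$, we have, for $T\ge1$,

$$\psi(h)\le8(\kappa-h)_+^2+2T^{-2}e^{-\beta^2T^2/2}\,e^{-(h-\kappa)_+^2/8}.$$

The free endpoint $h^0=y+T/2+B_T$ is distributed as $e^h dh$, and $\nu[(h_T-h^0)^2]\le T$. Splitting according to whether $|h_T-h^0|>1$ gives $\nu[e^{-(h_T-\kappa)_+^2/8}]\le T+C(\kappa)$. We can therefore fix $T$ so that the overlap is as small as desired and

$$\nu[\psi(h_T)]<\eta/(2T^2).\tag{A1}$$

**Discretization.** Cut $[0,T]$ into $n$ steps of length $\Delta$, with normalized Brownian increments $g^k$. On each step, replace $\sigma-1$ by its average $\phi_k$ over the preceding step, with $\phi_1=\phi_n=0$. This converges in $L^2(\nu\otimes dt)$ as $n\to\infty$, and by Jensen's inequality it does not raise the cost.

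By sampling successive conditional laws, we may realize $\phi_k$ as a function of $y$, of $g^1,\dots,g^{k-1}$, and of an independent mark $U$ uniform on $[0,1]^n$. Approximate this function in $L^2(\nu)$ by a bounded Lipschitz one that vanishes for $|y|\ge L$. Put $F_k=\phi_k\,\chi(g^k)$, where $\chi$ is a symmetric clipping at a large value. Then

$$\tilde h=y+\frac T2+\sqrt\Delta\sum_{k=1}^n(g^k+F_k)$$

is arbitrarily close to $h_T$ in $L^2(\nu)$, and $\nu[F_k^2]<1-\eta$. Because $\sqrt\psi$ and $(\kappa-h)_+$ are Lipschitz, $\tilde h$ also has small overlap and satisfies (A1).

**Iteration.** We work in the first $d'=\lceil(1-\eta)d\rceil$ coordinates. Let $A$ have rows $\sqrt{d/d'}\,a_p$, restricted to these coordinates, for the obstacles with $|y_p|\le L$. Draw a mark $U_p$ for each obstacle and standard Gaussian vectors $\zeta^k$. Starting from $s^1=\zeta^1$ and $f^0=0$, iterate

$$\begin{aligned}g^k&=As^k-f^{k-1},\\ f^k_p&=F_k(y_p,U_p,g^1_p,\dots,g^k_p),\\ s^{k+1}&=A^{\mathsf T}f^k-b_ks^k+c_k\zeta^{k+1},\end{aligned}$$

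with $b_k=\nu[\partial_{g^k}F_k]/(1-\eta)$ and $c_k^2=1-\nu[F_k^2]/(1-\eta)$. The output is $x=\sqrt{\Delta d/d'}\,\sum_{k=1}^ns^k$.

We use state evolution in the following form [15]. Let $A$ be $M\times d'$ with independent $N(0,1/d')$ entries and $M/d'\to\alpha$. Let rows and columns carry i.i.d. square-integrable data, independent of $A$. Let $s^k$ be an entrywise Lipschitz function of $\xi^1,\dots,\xi^{k-1}$ and the column data, and $f^k$ one of $g^1,\dots,g^k$ and the row data, where

$$g^k=As^k-\sum_{j<k}\mathbb E[\partial_js^k]\,f^j,\qquad \xi^k=A^{\mathsf T}f^k-\alpha\sum_{j\le k}\mathbb E[\partial_jf^k]\,s^j .$$

Then empirical averages of pseudo-Lipschitz functions converge in probability. In the limit, $g$ and $\xi$ are centered Gaussian vectors independent of the data, with $\mathbb Eg^kg^j=\mathbb Es^ks^j$ and $\mathbb E\xi^k\xi^j=\alpha\,\mathbb Ef^kf^j$.

Our rows differ from Gaussian ones by uniform factors $1+o(1)$, and our labels can be coupled within $o(1)$ to their limiting law. The iteration is Lipschitz, so neither difference affects the limit. Because $\chi$ is odd, induction gives $\nu[F_kF_j]=\nu[\partial_{g^j}F_k]=0$ for $j<k$. Our iteration therefore has the stated form, with $\mathbb Eg^kg^j=\delta_{kj}$.

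It follows that $|x|^2/d\to T$ and, by Eq. (1), that the gaps of these obstacles are distributed as $\tilde h$. The remaining obstacles are independent of $x$. Their projections $a_p\cdot x$ are asymptotically Gaussian with sub-Gaussian tails, which dominate the label intensity. Hence, in probability,

$$\mathcal E_\kappa(x)\to\nu[(\kappa-\tilde h)_+^2],\qquad \frac1d\sum_p\psi(h_p(x))\to\nu[\psi(\tilde h)].\tag{A2}$$

**Stability.** Run the iteration from a general origin $z$, with the same noise and marks. Let $\mathcal G$ consist of those $z$ for which the window $|h_p(z)|\le L$ holds at most $Cd$ obstacles, $\|A\|\le C$, and all $|\zeta^k|^2\le2d$. For large $C$, we have $\mathbb P(0\in\mathcal G)\to1$, and $|v|=O(\sqrt d)$ on $\mathcal G$. This settles Eq. (4) when $|z-z'|>\sqrt d$.

For closer points, run both iterations on the union of the two windows. The extra rows have $f=0$ and do not change the outputs. The two matrices differ by a rank-one term of norm $O(|z-z'|/\sqrt d)$, and the two label vectors differ by $O(|z-z'|)$. By induction, every iterate differs by $O(|z-z'|)$. Together with (A2), this shows that $e^\kappa$ is stably reachable.

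**Removing the last overlaps.** We use the reserved coordinates, in the spirit of Ref. [16]. Consider the $O(d^2)$ obstacles with $y_p\le\ln d$. Conditionally on everything used so far, the reserved blocks of the $a_p$ have independent uniform directions. We can write them as $\lambda_pG_p/\sqrt d$, where the $G_p$ are fresh standard Gaussian vectors and all $\lambda_p\in[\frac12,2]$ with high probability.

Put $\ell_p=\ell(h_p(x))$. By the minimax theorem, a vector $e$ in the reserved coordinates with $|e|\le\sqrt d/T$ and all $G_p\cdot e/\sqrt d\ge-\ell_p$ exists if

$$\min_{f\ge0,\ |f|=1}\Big(|G^{\mathsf T}f|/T+\sum_pf_p\ell_p\Big)\ge0.$$

By Gordon's min–max inequality [17], this condition fails with probability at most

$$2\,\mathbb P\Big(|g'|/T\le\big|(g/T-\ell)_+\big|\Big),$$

where $g'\in\mathbb R^{d-d'}$ and $g$ are independent standard Gaussian vectors. Both norms concentrate, so by (A1) and (A2) this probability vanishes.

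The definition of $\ell$ then gives $h_p(x)+a_p\cdot e\ge\kappa-2\beta$ for all these obstacles. The algorithm finds the shortest $e$ in the reserved coordinates that obeys these linear inequalities, which is a convex quadratic program. Since $e\perp x$, we get $h_p(x+e)\ge\kappa-2\beta$.

Obstacles with $y_p>\ln d$ are independent of $x+e$. The expected number of them with gap below $\kappa$ is at most $d\int_{\ln d}^\infty e^{y-c'y^2}dy\to0$. As $\kappa<\kappa_*$ and $\beta>0$ were arbitrary, (b) follows. ∎

## Appendix B: The Budget

The budget appears in Refs. [11, 13]. We need a version that holds for all covariances at once, which we obtain by the union bound of Subag [8].

**Lemma 2.** *Fix $\alpha,\beta>0$ and $\Gamma>1$. Let $n_1,\dots,n_M$ be independent uniform unit vectors, with $M\le\alpha d$. For large $d$, with probability at least $1-e^{-d}$, every symmetric matrix with $\Gamma^{-1}\le Q\le\Gamma$ and $\operatorname{tr}Q=d$ satisfies*

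$$\sum_i(\sigma_i-1)^2\le(1+\beta)d,\qquad\sigma_i=(n_i^{\mathsf T}Qn_i)^{1/2}.$$

*Proof.* For $\vartheta\in[-\Gamma,1-1/\Gamma]^M$, set

$$\Sigma=\sum_i\vartheta_in_in_i^{\mathsf T},\qquad\lambda_\vartheta=1+\frac1d\sum_i\frac{\vartheta_i}{1-\vartheta_i},\qquad D_\vartheta=\operatorname{tr}(\Sigma-\lambda_\vartheta)_+ .$$

The choice $\vartheta_i=1-1/\sigma_i$ gives

$$\sum_i(\sigma_i-1)^2-d=\operatorname{tr}Q(\Sigma-\lambda_\vartheta)\le\Gamma D_\vartheta.$$

It therefore suffices to show that $D_\vartheta\le\beta d/\Gamma$ for all $\vartheta$.

First take a deterministic sequence with $d^{-1}\sum_i\delta_{\vartheta_i}\to\mu$. By the Marchenko–Pastur theorem [18], the spectrum of $\Sigma$ converges to a law whose Stieltjes transform $g(\lambda)\sim1/\lambda$ obeys

$$\lambda=R(g):=\frac1g+\int\frac{\vartheta\,\mu(d\vartheta)}{1-\vartheta g}.$$

We claim that its upper edge $\lambda_+$ is at most $R(1)=\lim\lambda_\vartheta$. This is clear if $g$ takes the value $1$ on $(\lambda_+,\infty)$. Otherwise, $g$ tends to some $g_+\le1$ at the edge, and $\lambda_+=R(g_+)$. Then $R'(g_+)=0$, or else $g$ would continue as a real analytic function across the edge. The function

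$$g^2R'(g)=\int\Big(\frac{\vartheta g}{1-\vartheta g}\Big)^2\mu(d\vartheta)-1$$

is nondecreasing on $(0,1]$, so $R(g_+)\le R(1)$, as claimed.

The matrix $N$ with rows $n_i$ has $\|N\|\le C$ outside an event of probability $e^{-2d}$. By the claim and compactness, $D_\vartheta/d\to0$ in probability, uniformly over deterministic $\vartheta$.

On $\{\|N\|\le C\}$, $D_\vartheta$ is $O(\sqrt d)$-Lipschitz in $N$ for the Frobenius norm. Concentration on a product of spheres, applied to a Lipschitz extension, gives

$$\mathbb P\big(D_\vartheta>\beta d/(2\Gamma),\ \|N\|\le C\big)\le e^{-cd^2}.$$

Finally, $D_\vartheta/d$ is $O(1)$-Lipschitz in $\vartheta$ for the supremum norm. A union bound over a net of $e^{O(d)}$ points completes the proof. ∎

## Appendix C: From a Stable Protocol to a Schedule

Suppose that a stable protocol has $0\in\mathcal G$ and $\mathcal E_\kappa(X(0))\le\epsilon$ with probability at least $\pi_0>0$ along a subsequence of dimensions. Fix a small $\beta$ and a large $L_0$. The remaining parameters are chosen in the order $\delta,S,L,\theta,d$.

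**Extension.** We extend $v$ from $\mathcal G$ by the explicit Kirszbraun formula [19]. It gives the $\Lambda$-Lipschitz extension $\nabla_\xi(\operatorname{conv}\Psi)(x,0)$, where $\operatorname{conv}$ denotes the convex envelope and

$$\Psi(x,\xi)=\inf_{z\in\mathcal G}\Big[v(z)\cdot\xi+\tfrac\Lambda2|x-z|^2\Big]+\tfrac\Lambda2|x|^2+\Lambda|\xi|^2.$$

A translation changes $\Psi$ only by an affine function of $x$, so the extension is covariant. Project it onto the ball of radius $\Lambda\sqrt d$, and set $v=0$ if $\mathcal G$ is empty. Now $v$ is a stationary field that obeys Eq. (4) everywhere.

**A nearly typical origin.** Let $P_s$ denote Gaussian smoothing with covariance $sI$, and put $\alpha(s)=\mathbb E|P_sv(0)|^2/d\le\Lambda^2$. Draw $z\sim N(0,S'I)$ with $S'=\Lambda^2/\delta$. Averaging $P_Sv(z)$ over $z$ gives $P_{S+S'}v(0)$, so stationarity implies

$$\mathbb E|P_Sv(z)-P_{S+S'}v(0)|^2=d\,[\alpha(S)-\alpha(S+S')].$$

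By telescoping, the bracket is at most $\delta$ for one of the first $\lceil\Lambda^2/\delta\rceil$ multiples $S$ of $S'$. Pass to a subsequence on which $S$ is fixed, and define

$$m_0=z+P_Sv(z),\qquad o=z+P_{S+S'}v(0).$$

Then $|m_0-o|^2\le\sqrt\delta\,d$ outside an event of probability $\sqrt\delta$.

Given the obstacles and the protocol's randomness, $o$ is Gaussian with covariance $S'I$ and a mean of norm at most $\Lambda\sqrt d$. Its relative entropy with respect to $N(0,S'I)$ is at most $\delta d/2$. The same bound then holds for the configuration seen from $o$ with respect to the Poisson law. An event of Poisson probability at most $e^{-cd}$ thus has probability at most $\delta/(2c)+o(1)$ when seen from $o$.

**The window.** Measure labels $y_i$ and vectors $a_i$ from $o$. Cut $[-L_0,L)$ into bins $I$ of width $\beta$, with masses $\nu_I=\int_Ie^ydy$. For large $d$, the following hold outside an event of Poisson probability $e^{-cd}$, where $c$ depends only on $\beta$ and $L_0$:

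1. Each bin holds between $(1-\beta)\nu_Id$ and $2\nu_Id$ obstacles.
2. The matrix of their vectors $a_i$ has squared norm at most $C(1+\nu_I)$, with $C$ universal.
3. Lemma 2 holds for the whole window, with any prescribed $\Gamma$ and with $a_i=(1+O(1/d))n_i$ in place of $n_i$.

In particular, the matrix $A$ of the whole window has bounded norm.

Discard the obstacles with $|a_i\cdot(m_0-o)|>\beta$. By item 2, each bin loses at most $C(1+\nu_I)\sqrt\delta\,d/\beta^2$ of them. For small $\delta$, independently of $L$, each bin therefore keeps at least $(1-2\beta)\nu_Id$ obstacles, and these satisfy $h_i(m_0)\le y_i+2\beta$.

**The martingale.** Let $W$ and $W'$ be fresh Brownian motions. The martingale $m_t=P_{S-t}X(z+W_t)$ starts at $m_0$ and ends at $X(z+W_S)$. By stationarity, $\mathcal E_\kappa(m_S)\le\epsilon$ with probability at least $\pi_0$.

For small $\delta$, we can thus fix a realization of the obstacles, the protocol's randomness and $z$ for which all the preceding properties hold and the conditional success probability is at least $\pi_0/2$. From now on only $W$ and $W'$ are random.

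Put $x_t=m_t-m_0+\sqrt\theta\,W'_t$, with $\theta\le1$. Its covariance rate satisfies $\theta\le Q_t\le\Lambda':=(\Lambda+1)^2+1$. Define the clock $\tau_t=\int_0^t\operatorname{tr}Q_s\,ds/d$ and the horizon $T=\mathbb E\tau_S\le\Lambda'S$.

The vector $x_S$ is a Lipschitz function of Gaussian variables, so $|x_S|^2/d-T\to0$ in $L^2$. By Itô's formula, $|x_S|^2/d-\tau_S$ is centered with variance $O(1/d)$. Hence $\mathbb E|\tau_S-T|\to0$. Similarly, $|m_S-m_0|^2/d=T-\theta S+o(1)$ and $(m_0-o)\cdot(m_S-m_0)/d=o(1)$ in probability. Equation (1) then gives, uniformly over the window,

$$h_i(m_S)\le h_i(m_0)+T/2+a_i\cdot(m_S-m_0)+o(1).$$

Let $V$ be the Euclidean norm of the vector with entries $(\kappa-h_i(m_0)-T/2-a_i\cdot x_S)_+$. Choose $\theta$ so that $\theta S\|A\|^2\le\epsilon$, using the bound from item 2. Then $V\le3\sqrt{\epsilon d}$ with probability at least $\pi_0/4$. Because $V$ is $O(1)$-Lipschitz in the Gaussian variables, $\mathbb EV^2\le10\epsilon d$ for large $d$.

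**The schedule.** Reparametrize time by $\tau$. By Lévy's characterization, $a_i\cdot x=\int\sigma_i\,dB_i$, where $B_i$ is a Brownian motion and $\sigma_i^2=d\,a_i^{\mathsf T}Qa_i/\operatorname{tr}Q$. Item 3, with $\Gamma=\Lambda'/\theta$, gives $\sum_i(\sigma_i-1)^2\le(1+\beta)d$ at all times.

Stop at time $T$, continuing with $\sigma_i=1$ if the clock ends earlier. This changes the endpoints by a total mean square of $O(d)\,\mathbb E|\tau_S-T|=o(d)$.

We now assign a process to each label:

- A label in bin $I$ picks a kept obstacle $i$ of that bin uniformly and uses $(\sigma_i,B_i)$. Then $y\ge h_i(m_0)-3\beta$, and each obstacle receives weight at most $1/((1-2\beta)d)$.
- Labels below $-L_0$ use $\sigma=0$.
- Labels above $L$ use $\sigma=1$. We take $L$ so large that their overlap is at most $\epsilon$ for every $T\le\Lambda'S$.

The cost of this schedule, and its overlap at level $\kappa-3\beta$, are at most

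$$\frac{1+\beta}{1-2\beta}+e^{-L_0}\qquad\text{and}\qquad\frac{11\epsilon}{1-2\beta}+\epsilon+\int_{-\infty}^{-L_0}(\kappa-y)^2e^ydy .$$

Letting $\epsilon,\beta\to0$ and $L_0\to\infty$ shows that every stably reachable density has $\kappa\le\kappa_*$. This completes (a). ∎

## Appendix D: Stability of Physical Protocols

Choose $\kappa$ with $\hat\varphi_*<e^\kappa<\hat\varphi$. By (a), the corollary follows once stability is checked.

**Steepest ascent.** Stopped at level $\kappa$, this is the gradient flow of $\mathcal U=d\min(\kappa,\min_ph_p)$. The function $\mathcal U-|x|^2/2$ is concave. The time-$t$ map is therefore $e^t$-Lipschitz, and $\int|\dot x|^2dt$ equals the increase of $\mathcal U$ [20].

Let $\mathcal G$ be the set of $z$ within $C\sqrt d$ of a point $z'$ with $\mathcal U(z')\ge0$. By (b) and (c), $\mathbb P(0\in\mathcal G)\to1$ for large $C$. The Cauchy–Schwarz inequality gives $|v(z')|\le\sqrt{t\kappa d}$. Hence $|v(z)|\le\sqrt{t\kappa d}+(e^t+1)C\sqrt d$, and Eq. (4) holds.

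**Brownian compression.** Drive two tracers $x$ and $x'$ with the same noise. When $x$ touches $p$, we have $|x-p|\le|x'-p|$, and so

$$2(x-x')\cdot(x-p)=|x-x'|^2+|x-p|^2-|x'-p|^2\le|x-x'|^2 .$$

Adding the symmetric inequality shows that $\ln|x-x'|^2$ increases by at most $K+K'$. Equation (4) therefore holds on the set of starting points with $K\le C$ and displacement at most $C\sqrt d$. ∎

## Appendix E: The Lower Bound

**Proof of Lemma 1.** We recover a diffusion from its marginals, as in Ref. [21].

First join the profile $H_{\rm in}=\ln(w+b)$, with $b$ small, to $H_0$ by the move

$$q=w-\tau^{-1}\int_0^w(H_0-H_{\rm in}).$$

Because $|q-w|\le C_b\ln(1+w)/\tau$, this move is admissible for large $\tau$. As $\tau\to\infty$, its two endpoint costs tend to $\mathcal C(w,u_{\rm in})\le b$ and $\mathcal C(w,u_0)$.

During any move, let $H_t=H+\frac t2(1-q')$ for $0\le t\le2\tau$. The cost $\mathcal C(q,u_t)$ is convex in $t$, and hence bounded by its endpoint values. Let $\rho_t$ and $\mu_t$ be the images under $H_t$ of $dw$ and $qu_t\,dw$. For a test function $f$, integration by parts gives

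$$\frac{d}{dt}\int f(H_t)\,dw=\frac12\int f'\,d\rho_t+\frac12\int f''\,d\mu_t .$$

Convolve both measures with $k(h)=\operatorname{sech}(h/\varepsilon)/(\pi\varepsilon)$, and put $\sigma^2=(k*\mu_t)/(k*\rho_t)$. Since $qu_t$ is bounded and $|k^{(j)}|\le C_jk$, the function $\sigma$ is bounded together with its $h$-derivatives.

The density $k*\rho_t$ solves the Fokker–Planck equation of Eq. (2) with this $\sigma$. Testing it against solutions of the backward equation, which decay faster than any exponential, identifies it with the marginal of that diffusion started from $k*\rho_0$. The Cauchy–Schwarz inequality gives

$$\int(\sigma-1)^2\,(k*\rho_t)\,dh\le\mathcal C(q,u_t).$$

For $y>1+\ln b$, we have $e^y\le(1+o(1))\,(k*\rho_0)(y)$ uniformly as $\varepsilon\to0$. Use this diffusion for those labels, and $\sigma=0$ for the others. The final measure $\rho_T$ is supported on $[H_n(0),\infty)$. Taking $b$ small, then $\tau$ large, then $\varepsilon$ small makes the overlap at level $H_n(0)$ arbitrarily small, at a cost of at most $\bar c+o(1)$. A shift by $\ln\bar c$ finishes the proof. ∎

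**The certificate.** Table I defines a function $u$ and two piecewise quadratic functions with $q_j(0)=q_j'(0)=0$. Both have $q_j'=1$ for $w\ge9$. The moves $(q_1,0.5)$ and $(q_2,0.105)$ join three profiles with slopes

$$u_-=u+0.5\,q_1'',\qquad u,\qquad u_+=u-0.105\,q_2'' .$$

All three slopes are positive, and all three profiles equal $\ln(w+2.8)$ for $w\ge9$. Since $\int_0^9u\,dw=1.3865$, the final profile has

$$e^{H(0)}=11.8\,e^{-1.3865+0.105}>3.275 .$$

**Table I.** The values of $q_j$ are given at the right end of each interval. The last five columns are upper bounds on the contributions to $10^4\,\mathcal C$.

| $w$ | $u$ | $q_1''$ | $q_2''$ | $q_1$ | $q_2$ | $(w,u_-)$ | $(q_1,u_-)$ | $(q_1,u)$ | $(q_2,u)$ | $(q_2,u_+)$ |
|---|---|---|---|---|---|---|---|---|---|---|
| 0–0.2 | 0.190 | 3.2 | 1.8 | 0.064 | 0.036 | 763 | 1400 | 1788 | 1840 | 1989 |
| 0.2–0.5 | 0.200 | 1.2 | 1.8 | 0.31 | 0.225 | 691 | 1213 | 2000 | 2180 | 2795 |
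| 0.5–0.8 | 0.235 | 0.5 | 1.8 | 0.6325 | 0.576 | 585 | 838 | 1352 | 1480 | 2260 |
| 0.8–1.2 | 0.250 | 0.17 | 1.05 | 1.1061 | 1.236 | 718 | 865 | 1155 | 1137 | 1691 |
| 1.2–2 | 0.225 | 0.04 | 0.05 | 2.0933 | 2.74 | 1145 | 1163 | 1323 | 947 | 989 |
| 2–3 | 0.192 | −0.026 | −0.30 | 3.3303 | 4.49 | 1119 | 949 | 806 | 311 | 141 |
| 3–4 | 0.163 | −0.036 | −0.24 | 4.5363 | 5.97 | 840 | 613 | 412 | 72 | 18 |
| 4–5 | 0.141 | −0.036 | −0.16 | 5.7063 | 7.25 | 664 | 434 | 235 | 19 | 14 |
| 5–7 | 0.121 | −0.038 | −0.07 | 7.9343 | 9.51 | 985 | 584 | 206 | 33 | 62 |
| 7–9 | 0.100 | −0.038 | −0.03 | 10.0103 | 11.57 | 782 | 451 | 76 | 32 | 54 |
| $>9$ | $\frac1{w+2.8}$ | 0 | 0 | | | 1778 | 708 | 708 | 12 | 12 |
| Total | | | | | | 10070 | 9218 | 10061 | 8063 | 10025 |

The entries come from three rules, and are rounded up.

- For $q=w$ on a finite interval, the primitive is $w-\frac43\sqrt u\,w^{3/2}+\frac12uw^2$.

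- For $q_1$ and $q_2$ on a finite interval, we use the three-point Simpson rule, which is here an upper bound. Indeed, $D=q'^2-2qq''$ is constant on each interval. It is nonnegative, because it starts at zero, increases whenever $q''$ decreases, and is positive where $q''<0$. Hence
$$(\sqrt q)''''=-\frac{3D(4q'^2+D)}{16\,q^{7/2}}\le0,$$
so the integrand has a nonnegative fourth derivative.

- For $w>9$, put $z=w+2.8$. The integrand is at most $(z-q)^2/(4z^{3/2}q^{1/2})$, where $z-q$ is constant and $z^{3/4}q^{1/4}$ has slope at least one. The tail is therefore at most $(z-q)^2/(4z^{3/4}q^{1/4})$, evaluated at $w=9$.

Lemma 1 with $\bar c=1.007$ gives $\hat\varphi_*>3.275/1.007>3.25$. ∎

## Appendix F: The Upper Bound

Take a schedule with cost at most $1+\epsilon$ and overlap at most $\epsilon$ at level $\kappa$. Fix $k\in\mathbb R$ and put $b=e^{k-2/3}$. Using the Brownian motion of the schedule, define a process reflected at $\ln b$,

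$$Y_t=\ln(e^y+b)+t/2+B_t+l_t,$$

where $l$ is the boundary local time. Under $\nu$, this process is stationary and reversible, with density $e^Y$ on $(\ln b,\infty)$. The event $E=\{Y_T\le k\}$ has mass $m=e^k-b$, and so

$$\kappa m-\sqrt{m\epsilon}\le\nu[1_Eh_T]=\nu\big[1_E(y+T/2+B_T)\big]+\nu\Big[1_E\int_0^T(\sigma-1)\,dB\Big].\tag{F1}$$

**The free term.** We have $Y_0-y=-\ln(1-be^{-Y_0})\ge be^{-Y_0}$. Hence

$$y+T/2+B_T\le Y_T-l_T-be^{-Y_0}.$$

By Itô's formula, $l_t+be^{-Y_t}$ is a martingale. Reversing time therefore gives

$$\nu[1_E(l_T+be^{-Y_0})]=\int_{\ln b}^ke^Y\,be^{-Y}dY=b(k-\ln b).$$

Also, $\nu[1_EY_T]=(k-1)e^k-(\ln b-1)b$. The first term in (F1) is thus at most $(k-1)m$.

**The controlled term.** Let $f_s(Y)=\mathbb P_Y(Y_s\le k)$, so that

$$1_E=f_T(Y_0)+\int_0^Tf'_{T-t}(Y_t)\,dB_t.$$

The derivative $f'_s$ solves the backward equation with an absorbing boundary and initial value $-\delta_k$. Writing $\gamma_s$ for the centered Gaussian density of variance $s$, the method of images gives

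$$f'_s(Y)=-e^{(k-Y)/2-s/8}\big[\gamma_s(Y-k)-\gamma_s(Y+k-2\ln b)\big].$$

It follows that

$$\int_{\ln b}^\infty f_s'(Y)^2e^Y\,dY=e^kN(s),\qquad N(s)=\frac{e^{-s/4}\,(1-e^{-4/(9s)})}{2\sqrt{\pi s}}.$$

By the Itô isometry and the Cauchy–Schwarz inequality, the second term in (F1) is at most $\sqrt{1+\epsilon}\,e^{k/2}J$, where $J=\int_0^\infty\sqrt{N(s)}\,ds$. This bound does not depend on $T$.

**Optimization.** Letting $\epsilon\to0$ gives

$$\kappa_*\le k-1+\frac{e^{-k/2}J}{1-e^{-2/3}}.$$

Minimizing over $k$ yields

$$\hat\varphi_*\le\frac{e\,J^2}{4\,(1-e^{-2/3})^2}.$$

The Cauchy–Schwarz inequality with weight $s^{-1/2}e^{-4s/25}$ bounds the remaining integral:

$$J^2\le\frac54\int_0^\infty e^{-9s/100}\big(1-e^{-4/(9s)}\big)\,ds=\frac{125}9\Big[1-\tfrac25K_1\big(\tfrac25\big)\Big]<1.754,$$

where $K_1$ is the modified Bessel function and $K_1(2/5)=2.18435\ldots$. Since $(1-e^{-2/3})^2>0.2367$, we obtain $\hat\varphi_*<5.04$. This completes (c). ∎
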